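\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title{Oscillatory Brascamp--Lieb Inequalities and the Sharp Hausdorff--Young Inequality on the Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussians determine the best constants in the Hausdorff--Young inequality (HYI) and in the Brascamp--Lieb inequality (BLI). The first is linear and has an oscillating kernel, while the second is multilinear and has a positive kernel. We study Gaussian integrals that are both multilinear and oscillatory, and that may take values in a Schatten class $S^q$ with $q\ge2$. We prove that Gaussians determine their norms whenever the input exponents lie in $(1,2]$. As a consequence, the best constant in the HYI on the Heisenberg group $\HH_d$ equals that on $\R^{2d+1}$ for every $1<p\le2$. Klein and Russo proved this in 1978 when the conjugate exponent is an even integer. The proof uses the scheme of subadditivity and rotation of Anantharam, Jog and Nair, with subadditivity established only for the second variation at a maximizer.
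\end{abstract}

\section{Introduction}

Many sharp inequalities in analysis and information theory have Gaussian extremizers, and a common mechanism explains this. One first shows that two copies of the problem gain nothing from interacting. One then rotates the product of two extremizers and concludes that the product is unchanged. The first step usually comes from the chain rule for entropy, from positivity of a kernel, or from Minkowski's integral inequality. None of these applies directly to a multilinear integral with an oscillating kernel, or to the Fourier transform on a noncommutative group.

In this paper we show that the first step is needed only to second order, and that in this form it holds in both settings. We begin by recalling the two inequalities involved.

Throughout, $p'$ is the exponent conjugate to $p$, and
\[
\kappa_p:=\big(p^{1/p}/p'^{\,1/p'}\big)^{1/2}.
\]
We write $\|\cdot\|_{S^q}$ for the Schatten norm, which is the $\ell^q$ norm of the singular values. A \emph{Gaussian} is a nonzero multiple of $e^{-x^TAx/2}$, where $A$ is complex symmetric and $\re A\succ0$. Inner products are antilinear in the first argument.

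\paragraph{Hausdorff--Young inequality:}
Beckner \cite{Bec} proved that the Fourier transform on $\R^n$ satisfies
\begin{equation}\label{eq:beckner}
\|\hat f\|_{p'}\le\kappa_p^n\|f\|_p,\qquad 1<p\le2,
\end{equation}
with equality for real Gaussians. On the Heisenberg group $\HH_d$, which has dimension $2d+1$, the Fourier transform is operator valued and the left side involves Schatten norms. Klein and Russo \cite{KR} showed that the best constant is $\kappa_p^{2d+1}$ when $p'$ is an even integer. Their proof writes the Schatten norm as the $L^2$ norm of a convolution power, and so requires such an exponent.

For general $p$, a bound of Baklouti, Smaoui and Ludwig \cite{BSL} for nilpotent groups gives the larger constant $\kappa_p^{d+1}$. Cowling, Martini, M\"uller and Parcet \cite{CMMP} proved that the constant is at least $\kappa_p^{2d+1}$ and obtained partial results in the other direction. To our knowledge, the question of equality for all $p$ has remained open.

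\paragraph{Brascamp--Lieb inequality:}
The BLI \cite{BL} bounds integrals of products $\prod_jf_j(B_jx)$. Lieb proved the following two extensions of it and of \eqref{eq:beckner}.

\begin{theorem}[Lieb \cite{Lie}]\label{thm:lieb}
\begin{enumerate}
\item[(a)] Let $Q\succeq0$ be real, let the $B_j$ be surjective linear maps, and let $1<p_j<\infty$. The supremum of
$\big|\int e^{-x^TQx/2}\prod_jf_j(B_jx)\,dx\big|\big/\prod_j\|f_j\|_{p_j}$
is unchanged if the $f_j$ are required to be Gaussian.
\item[(b)] Let $Q$ be complex symmetric with $\re Q\succeq0$, and let $1<p\le q<\infty$. The $L^p\to L^q$ norm of the operator with kernel $e^{-(x,y)^TQ(x,y)/2}$ is determined by Gaussian inputs.
\end{enumerate}
\end{theorem}

Part (a) allows many functions but no phase, and part (b) allows a phase but only one input. There is an obstruction to combining the two proofs. Both show that norms multiply under tensor products, and this fails for general trilinear forms, even on Hilbert spaces \cite{WH}.

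\paragraph{Our contributions:}
We consider integrals of the form
\[
\int e^{-x^TQx/2}\prod_{j=1}^mf_j(B_jx)\,W(Lx)\,dx,
\]
where $Q$ is complex and $W$ is the Weyl representation, possibly the trivial one. Theorem \ref{thm:main} states that Gaussians determine the norm of this map from $\prod_jL^{p_j}$ to $S^q$ when $1<p_j\le2\le q<\infty$. Theorem \ref{thm:HY} deduces the sharp HYI for the Weyl transform and for $\HH_d$ at every exponent. We also show that these norms multiply under tensor products, that the condition $p_j\le2$ cannot be dropped for even one index, and that twisted convolution obeys a sharp Young inequality with an explicit constant.

The plan of the proof comes from Anantharam, Jog and Nair \cite{AJN}, who used it to unify the BLI with the entropy power inequality. They smooth the problem, prove a subadditivity lemma for two copies, rotate two maximizers, and read off Gaussianity from the case of equality. We keep these steps and change the lemma. Ours compares second variations, and it is tested on the generator of the rotation.

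\paragraph{Related work:}
The rotation argument appears in Lieb \cite{Lie} and Carlen \cite{Car}. The entropic version used in \cite{AJN} is due to Geng and Nair \cite{GN}. The closest precedent for our subadditivity lemma is the theorem of Gour and Friedland \cite{GF} that the minimum output entropy of a quantum channel is locally additive. We take from them the idea of multiplying a perturbation by a phase, so that a second-order condition for one copy controls two copies.

Ivanisvili and Kalantzopoulos \cite{IK} prove a multifunction version of the HYI in which absolute values are taken before the functions are multiplied. Gao and Adesso \cite{GA1,GA2} have recently proved Gaussian optimality for von Neumann and R\'enyi entropies of bosonic Gaussian states and channels; see also Beigi and Mehrabi \cite{BM}. The scalar case of Theorem \ref{thm:main} with three exponents equal to $2$ can be phrased as a min-entropy problem, and may overlap with \cite{GA2}. We do not use these results. The passage from the Weyl transform to $\HH_d$ follows \cite{KR}.

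\paragraph{Structure of the paper:}
Section \ref{sec:prelim} contains the definitions and Section \ref{sec:main} the main statements. Theorems \ref{thm:main} and \ref{thm:HY} are proved in Sections \ref{sec:proof} and \ref{sec:HY}. Section \ref{sec:range} gives a counterexample with one exponent above $2$. Section \ref{sec:special} treats twisted convolution, and Section \ref{sec:end} lists what remains open. Two calculations are deferred to the appendix.

\section{Preliminaries and notation}\label{sec:prelim}

On $\C^d$, the symbol $dz$ denotes Lebesgue measure divided by $\pi^d$.

\begin{definition}[Weyl transform]
For $z=(\xi+\ii\eta)/\sqrt2\in\C^d$, define a unitary operator on $L^2(\R^d)$ by
\[
W(z)\varphi(s):=e^{\ii\eta\cdot(s-\xi/2)}\varphi(s-\xi).
\]
The Weyl transform of $f$ is $W(f):=\int f(z)W(z)\,dz$. The number operator is $N:=\frac12(-\nabla^2+|s|^2-d)$. For $d=0$ we set $L^2(\R^0)=\C$, $W=1$ and $N=0$.
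\end{definition}

We use the following standard facts \cite{Fol,CG}.
\begin{enumerate}
\item[(W1)] $W(z)W(w)=e^{\ii\im(z\cdot\bar w)}W(z+w)$ and $W(z)^*=W(-z)$.
\item[(W2)] For each $U\in U(d)$ there is a unitary $\mathcal U$ that commutes with $N$ and satisfies $W(Uz)=\mathcal UW(z)\mathcal U^*$.
\item[(W3)] For $\eps>0$, the integral kernel of $e^{-\eps N}$ is a real Gaussian on $\R^{2d}$.
\item[(W4)] For $a>0$ we have $W(e^{-a|z|^2})=(a+\frac12)^{-d}\big(\frac{a-1/2}{a+1/2}\big)^N$.
\end{enumerate}

\begin{definition}[Heisenberg group]
The group $\HH_d$ is $\C^d\times\R$ with product
$(z,t)(w,u)=(z+w,\,t+u+\frac1{2\pi}\im(z\cdot\bar w))$
and Haar measure $dz\,dt$. Its Schr\"odinger representations are
\[
\pi_\lambda(z,t):=e^{2\pi\ii\lambda t}W(\sqrt\lambda\,z)\quad(\lambda>0),\qquad
\pi_\lambda(z,t):=e^{2\pi\ii\lambda t}W(\sqrt{|\lambda|}\,\bar z)\quad(\lambda<0).
\]
We write $\pi_\lambda(F):=\int F(z,t)\pi_\lambda(z,t)\,dz\,dt$. The Plancherel measure is $|\lambda|^d\,d\lambda$.
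\end{definition}

\begin{definition}[Oscillatory datum]
An oscillatory datum $(Q,\mathbf B,L)$ consists of a complex symmetric $n\times n$ matrix $Q$ with $\re Q\succeq0$, linear maps $B_j:\R^n\to\R^{n_j}$ for $1\le j\le m$ whose kernels have trivial intersection, and a real-linear map $L:\R^n\to\C^d$ with $d\ge0$. For Schwartz functions $f=(f_1,\dots,f_m)$ it defines the bounded operator
\[
\Gamma(f):=\int_{\R^n}e^{-x^TQx/2}\prod_{j=1}^mf_j(B_jx)\,W(Lx)\,dx .
\]
\end{definition}

\begin{definition}
Given a datum and exponents $p_1,\dots,p_m,q$, let
\[
M:=\sup_f\frac{\|\Gamma(f)\|_{S^q}}{\prod_j\|f_j\|_{p_j}}\in(0,\infty],
\]
where the $f_j$ range over nonzero Schwartz functions. Let $M_g$ be the same supremum over Gaussian $f_j$.
\end{definition}

If $d=0$, then $\Gamma(f)$ is a number and $q$ plays no role. Rescaling any of the measures multiplies $M$ and $M_g$ by the same constant.

\section{Main results}\label{sec:main}

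\begin{theorem}[Oscillatory BLI]\label{thm:main}
Let $1<p_j\le2$ for $1\le j\le m$, and let $2\le q<\infty$. Then $M=M_g$ for every oscillatory datum.
\end{theorem}

\begin{corollary}\label{cor:mult}
For these exponents, the constant $M$ of $(Q\oplus\tilde Q,\{B_j\oplus\tilde B_j\},L\oplus\tilde L)$ is the product of the constants of $(Q,\mathbf B,L)$ and $(\tilde Q,\tilde{\mathbf B},\tilde L)$.
\end{corollary}

The proof of Theorem \ref{thm:main} includes a uniqueness statement, which allows symmetries to be used in computing $M_g$. This leads to the second result.

\begin{theorem}[Sharp HYI]\label{thm:HY}
Let $1<p\le2$ and $d\ge1$. For all Schwartz functions $f$ on $\C^d$ and $F$ on $\HH_d$,
\begin{align}
\|W(f)\|_{S^{p'}}&\le\kappa_p^{2d}\,\|f\|_p,\label{eq:weylHY}\\
\Big(\int_\R\|\pi_\lambda(F)\|_{S^{p'}}^{p'}\,|\lambda|^d\,d\lambda\Big)^{1/p'}&\le\kappa_p^{2d+1}\,\|F\|_p.\label{eq:heisHY}
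\end{align}
Both constants are best possible.
\end{theorem}

By density, both inequalities extend to all of $L^p$. Theorem \ref{thm:main} also contains the following special cases, each with $d=0$.

\paragraph{Hausdorff--Young inequality:}
Take $m=2$, $p_1=p_2=p$, and the form $\iint e^{-2\pi\ii x\cdot y}f_1(x)f_2(y)\,dx\,dy$. Then $M=M_g$ is the reduction of \eqref{eq:beckner} to Gaussians.

\paragraph{Brascamp--Lieb inequality:}
A real $Q$ gives Theorem \ref{thm:lieb}(a) in the range $p_j\le2$. The new content is that an arbitrary quadratic phase may be inserted.

\paragraph{Gaussian wave functions:}
Take $p_j=2$, let the $B_j$ be the coordinate projections of $\R^n=\prod_j\R^{n_j}$, and let $\re Q\succ0$. The theorem says that the largest overlap of a Gaussian wave function with a product state is already reached over Gaussian product states, for any number of parties.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

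The proof has four steps, arranged as in \cite{AJN}.
\begin{itemize}
\item \textbf{Smoothing:} We replace $\Gamma$ by a form with a rapidly decaying Gaussian kernel, for which maximizers exist.
\item \textbf{Subadditivity:} The second-order condition at each of two maximizers implies a second-order inequality at their tensor product.
\item \textbf{Rotation:} Rotating the two copies into each other changes neither the kernel nor the norms. The generator of this rotation therefore gives equality in the subadditivity inequality.
\item \textbf{Equality:} Decay of the kernel makes the inequality strict on linear perturbations. This forces the two maximizers to be the same Gaussian.
\end{itemize}

\subsection{The Hilbert space case}

We first sketch the middle two steps when $d=0$ and every $p_j=2$. Let $\Lambda(f_1,\dots,f_m)$ be a form of norm one with a Gaussian kernel, and let $f$ be a normalized maximizer with $\Lambda(f)=1$. Freezing all but two arguments at $f$ gives operators $T_{jk}$. For perturbations $\phi_j\perp f_j$, the second-order condition reads
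\[
\re\sum_{j\ne k}\int\phi_j\,T_{jk}\phi_k\le\sum_j\|\phi_j\|_2^2 .
\]
All the $\phi_j$ may be multiplied by a common phase, so the block matrix $(T_{jk})$ is a contraction. In particular,
$\sum_{k\ne j}\|T_{kj}\phi\|_2^2\le\|\phi\|_2^2$ for $\phi\perp f_j$.

On two copies, $T_{jk}$ is replaced by $T_{jk}\otimes T_{jk}$. We move one of the two factors to the other side of the pairing:
\[
\Big|\sum_{j\ne k}\int F_j\,(T_{jk}\otimes T_{jk})F_k\Big|
\le\sum_{j\ne k}\|(T_{kj}\otimes1)F_j\|_2\,\|(1\otimes T_{jk})F_k\|_2
\le\sum_j\|F_j\|_2^2 .
\]
If $F_j$ is the derivative of $f_j\otimes f_j$ under rotation, then invariance of the kernel makes the two ends equal. The general proof repeats this calculation with weights, which come from the second derivatives of the $L^p$ and $S^p$ norms.

\subsection{Subadditivity lemma}

\subsubsection{Preliminaries}

Fix $\eps>0$. Let $\gamma_\eps$ be the $\mathcal N(0,\eps I)$ density, in any dimension, and put
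\[
R_\eps f_j:=\gamma_\eps*\big(e^{-\eps|\cdot|^2}f_j\big),\qquad
\Gamma_\eps(f):=e^{-\eps N}\,\Gamma(R_\eps f_1,\dots,R_\eps f_m)\,e^{-\eps N}.
\]
The map $R_\eps$ is a contraction on every $L^p$, and it sends Gaussians to Gaussians. Let $M_\eps$ be the norm of $\Gamma_\eps:\prod_jL^{p_j}\to S^q$.

Write $x_0=(s,t)\in\R^{2d}$ and $x=(x_0,x_1,\dots,x_m)$ with $x_j\in\R^{n_j}$. We refer to $x_j$ as block $j$, and write $I_j$ for the set of its coordinate indices. Set $p_0:=q'\in(1,2]$. For $j\ge1$ let $\|f_j\|$ be the $L^{p_j}$ norm. Let $\|f_0\|$ be the $S^{p_0}$ norm of the operator with integral kernel $f_0(s,t)$.

\begin{lemma}\label{lem:smooth}
There is a Gaussian $K(x)=c\,e^{-x^TPx/2}$, with $\re P\succ0$, such that $M_\eps$ is the norm of the form
\[
\Lambda(f_0,\dots,f_m):=\int K(x)\prod_{j=0}^mf_j(x_j)\,dx .
\]
This norm is attained.
\end{lemma}

\begin{proof}
The operator $\Gamma_\eps(f)$ has integral kernel $\int K(x)\prod_{j\ge1}f_j(x_j)\,dx_1\cdots dx_m$, where
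\[
K(x)=\int_{\R^n}e^{-y^TQy/2}\prod_{j\ge1}e^{-\eps|x_j|^2}\gamma_\eps(B_jy-x_j)\;\big[e^{-\eps N}W(Ly)e^{-\eps N}\big](s,t)\,dy .
\]
By (W3) and the Cauchy--Schwarz inequality, the last factor is bounded by $Ce^{-c'|x_0|^2}$ for some $c'>0$, uniformly in $y$. Since $y\mapsto(B_jy)_j$ is injective, the integral of $\prod_j\gamma_\eps(B_jy-x_j)$ over $y$ is bounded uniformly in $x$. Thus $K$ has Gaussian decay in $x$. It is a convergent integral of the exponential of a homogeneous quadratic form, so it has the stated form. Duality between $S^q$ and $S^{p_0}$ identifies $M_\eps$ with the norm of $\Lambda$.

The Hermite expansion of $K$ has rapidly decreasing coefficients. Hence $\Lambda$ is a uniform limit of finite-rank forms on bounded sets, and is weakly continuous there. All the spaces are reflexive, so the norm is attained.
\end{proof}

Until the end of Lemma \ref{lem:unique} we rescale $K$ so that $\Lambda$ has norm one. A \emph{maximizer} is a tuple $f=(f_0,\dots,f_m)$ with $\|f_j\|=1$ for all $j$ and $\Lambda(f)=1$. Given a maximizer, define for $k\ne j$
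\[
g_j(x_j):=\int K\prod_{i\ne j}f_i,\qquad
(T_{jk}\phi)(x_j):=\int K\,\phi(x_k)\prod_{i\ne j,k}f_i,
\]
where the integrals are over all blocks except $j$. Each $g_j$ is a Schwartz function, and each $T_{jk}$ is bounded on $L^2$. Moreover $T_{jk}f_k=g_j$ and $\int\psi\,T_{jk}\phi=\int\phi\,T_{kj}\psi$.

The function $g_j$ has dual norm one and $\int f_jg_j=1$. For $j\ge1$, equality in H\"older's inequality gives $f_j=|g_j|^{p_j'-2}\bar g_j$. Since $p_j'\ge2$, this function is $C^1$ and rapidly decreasing. For $j=0$, strict convexity of $S^{p_0}$ gives singular value expansions
\[
f_0=\sum_a\sigma_a\,u_a(s)v_a(t),\qquad g_0=\sum_a\sigma_a^{p_0-1}\,\bar u_a(s)\bar v_a(t),\qquad 0<\sigma_a\le1 .
\]
The functions $u_a$ and $v_a$ are Schwartz because $g_0$ is. We complete both families to orthonormal bases, using new indices that carry the value $\sigma=0$.

We now introduce coordinates in which the two kinds of block look alike. Functions in the role of $f_j$ are called \emph{inputs}. Functions in the role of $g_j$, including the values of $T_{jk}$, are called \emph{outputs}.
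\begin{itemize}
\item For $j\ge1$, let $\Omega_j:=\{f_j\ne0\}$ with Lebesgue measure. An input $\phi$ has coordinates $\phi\bar f_j/|f_j|$, and an output $\gamma$ has coordinates $\gamma f_j/|f_j|$. Set $\phi^\tau:=\phi$ and $(\alpha,\beta):=(|f_j|,|f_j|)$.
\item Let $\Omega_0:=\{(a,b):\sigma_a+\sigma_b>0\}$ with counting measure. An input has coordinates $\phi_{ab}=\int\phi\,\bar u_a\bar v_b$, and an output has coordinates $\gamma_{ab}=\int\gamma\,u_av_b$. Set $\phi^\tau_{ab}:=\phi_{ba}$ if $\sigma_a\sigma_b>0$, and $\phi^\tau_{ab}:=0$ otherwise. Set $(\alpha,\beta):=(\sigma_a,\sigma_b)$.
\end{itemize}
If $\phi$ vanishes off $\Omega_j$, then $\int\phi\gamma$ may be computed in coordinates. With $p=p_j$, define weights on $\Omega_j$ by
\begin{equation}\label{eq:weights}
h:=\frac{\alpha^p-\beta^p}{\alpha^2-\beta^2},\qquad
\ell:=\frac{\alpha\beta^{p-1}-\alpha^{p-1}\beta}{\alpha^2-\beta^2},\qquad\text{so that}\qquad
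h\mp\ell=\frac{\alpha^{p-1}\mp\beta^{p-1}}{\alpha\mp\beta}.
\end{equation}
They are extended by continuity to $\alpha=\beta$. \emph{Every formula containing $h$ or $\ell$ is read in coordinates on $\Omega_j$.} Because $p\le2$, we have
\begin{equation}\label{eq:wbounds}
0\le\ell\le h,\qquad \tfrac p2\max(\alpha,\beta)^{p-2}\le h\le\max(\alpha,\beta)^{p-2}.
\end{equation}
The coordinates of $f_j$ and $g_j$ are real and are supported where $\alpha=\beta$. They satisfy
\begin{equation}\label{eq:diag}
hf_j=\tfrac p2\,g_j,\qquad \ell f_j=\big(1-\tfrac p2\big)g_j .
\end{equation}

Let $H_j$ be the Hilbert space of inputs that vanish off $\Omega_j$, with norm $\|\phi\|_H^2:=\int h|\phi|^2<\infty$. By \eqref{eq:wbounds}, it embeds continuously in $L^2$. Put
\[
H_j^0:=\Big\{\phi\in H_j:\int\phi g_j=0\Big\},\qquad H^0:=\bigoplus_{j=0}^mH_j^0 .
\]
By \eqref{eq:diag}, $H_j^0$ is the orthogonal complement of $f_j$ in $H_j$.

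We will also use a second maximizer $\tilde f$, possibly equal to $f$. Objects built from it carry a tilde. In block $j$, the generator of rotations of the two copies is
\[
\cR:=\sum_{\nu\in I_j}\big(x^\nu\otimes\partial_\nu-\partial_\nu\otimes x^\nu\big).
\]
The next lemma records how the norms and their gradients vary. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:calc}
Fix a block $j$ and omit it from the notation.
\begin{enumerate}
\item[(a)] For $\phi$ in a dense subspace of $H_j^0$ and real $t\to0$,
\[
\|f+t\phi\|=1+\frac{t^2}2\Big(\int h|\phi|^2-\re\int\ell\,\phi\,\phi^\tau\Big)+o(t^2).
\]
\item[(b)] Let $D=\theta\cdot\nabla+\ii\,w\cdot x$ with real vectors $\theta,w$, and let $\bar D=\theta\cdot\nabla-\ii\,w\cdot x$. Then $Df\in H_j$ and
\begin{equation}\label{eq:cov}
\bar Dg=h\,\overline{Df}-\ell\,(Df)^\tau .
\end{equation}
\item[(c)] The conclusions of (b) also hold for $f\otimes\tilde f$, $g\otimes\tilde g$ and $D=\bar D=\cR$. Here the domain and the weights are those built from the pair $(\alpha\tilde\alpha,\beta\tilde\beta)$.
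\end{enumerate}
\end{lemma}

\subsubsection{Proof of subadditivity}

On $H^0$ consider the bounded symmetric bilinear form
\[
b(\phi,\psi):=\sum_{j\ne k}\int\psi_j\,T_{jk}\phi_k+\sum_j\int\ell\,\phi_j^\tau\psi_j .
\]
It satisfies $b(\phi,\psi)=\langle\Theta\phi,\psi\rangle$, where $\Theta$ is the antilinear operator given by
\begin{equation}\label{eq:theta}
h\,\overline{(\Theta\phi)_j}=\sum_{k\ne j}T_{jk}\phi_k+\ell\,\phi_j^\tau .
\end{equation}
This operator maps $H^0$ into itself. Indeed $\int f_jT_{jk}\phi_k=\int\phi_kg_k=0$, and $\int\ell\phi_j^\tau f_j=0$ by \eqref{eq:diag}. Symmetry of $b$ shows that $\Theta^2$ is a linear self-adjoint operator with $\langle\phi,\Theta^2\phi\rangle=\|\Theta\phi\|_H^2$.

Let $\Delta_j$ be the compression of $1-\Theta^2$ to $H_j^0$, and put $h_*:=h-\ell^2/h$.

\begin{lemma}\label{lem:row}
The operator $\Theta$ is a contraction, so $\Delta_j\succeq0$. For $\phi\in H_j^0$,
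\begin{equation}\label{eq:row}
\sum_{k\ne j}\int_{\Omega_k}\frac{|T_{kj}\phi|^2}{h}=\int_{\Omega_j}h_*|\phi|^2-\langle\phi,\Delta_j\phi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Take each $\phi_j$ in the dense subspace of Lemma \ref{lem:calc}(a). Then
\[
\Lambda(f+t\phi)=1+\frac{t^2}2\sum_{j\ne k}\int\phi_jT_{jk}\phi_k+O(t^3).
\]
Comparing this with $\re\Lambda(f+t\phi)\le\prod_j\|f_j+t\phi_j\|$ gives $\re b(\phi,\phi)\le\|\phi\|_H^2$. By continuity the bound holds on all of $H^0$. Replacing $\phi$ by $e^{\ii\vartheta}\phi$ improves it to $|b(\phi,\phi)|\le\|\phi\|_H^2$.

For unit vectors $\phi$ and $\psi$, polarization now gives
\[
4|b(\phi,\psi)|\le\|\phi+\psi\|_H^2+\|\phi-\psi\|_H^2=4 .
\]
Thus $\Theta$ is a contraction. Finally, if $\phi$ lies in block $j$, then \eqref{eq:theta} gives
\[
\|\Theta\phi\|_H^2=\sum_{k\ne j}\int\frac{|T_{kj}\phi|^2}h+\int\frac{\ell^2}h|\phi|^2,
\]
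which is \eqref{eq:row}.
\end{proof}

\begin{lemma}[Subadditivity lemma]\label{lem:sub}
For $0\le j\le m$, let $F_j\in H_j^0\otimes\tilde H_j^0$ be a finite sum of elementary tensors. Then
\begin{align*}
\Big|\sum_{j\ne k}\int F_j\,(T_{jk}\otimes\tilde T_{jk})F_k\Big|
\le{}&\sum_j\int_{\Omega_j\times\tilde\Omega_j}\frac{h_*\tilde h+h\tilde h_*}2\,|F_j|^2\\
&-\frac12\sum_j\big\langle F_j,(\Delta_j\otimes1+1\otimes\tilde\Delta_j)F_j\big\rangle .
\end{align*}
\end{lemma}

\begin{proof}
Since $T_{kj}$ is the transpose of $T_{jk}$, the $(j,k)$ term on the left equals
\[
\int_{\Omega_k\times\tilde\Omega_j}\big[(T_{kj}\otimes1)F_j\big]\,\big[(1\otimes\tilde T_{jk})F_k\big].
\]
Its modulus is at most
\[
\frac12\int_{\Omega_k\times\tilde\Omega_j}\frac{\tilde h}{h}\,\big|(T_{kj}\otimes1)F_j\big|^2
+\frac12\int_{\Omega_k\times\tilde\Omega_j}\frac{h}{\tilde h}\,\big|(1\otimes\tilde T_{jk})F_k\big|^2 .
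\]
Fix $j$ and sum the first integral over $k\ne j$. Expand $F_j$ in an orthonormal basis of $\tilde H_j^0$ and apply \eqref{eq:row} to each coefficient. The result is
\[
\int h_*\tilde h\,|F_j|^2-\langle F_j,(\Delta_j\otimes1)F_j\rangle .
\]
In the same way, for fixed $k$, the sum of the second integral over $j\ne k$ is
\[
\int h\tilde h_*\,|F_k|^2-\langle F_k,(1\otimes\tilde\Delta_k)F_k\rangle .
\]
Adding these proves the lemma.
\end{proof}

To use this lemma we must compare its weight with the weights of the two-copy problem. The required inequality is also proved in Appendix \ref{app}.

\begin{lemma}\label{lem:scalar}
Let $1<p\le2$, and let $\alpha,\beta,\tilde\alpha,\tilde\beta\ge0$ with $(\alpha\tilde\alpha,\beta\tilde\beta)\ne(0,0)$. Denote by $h^{(2)}$ and $\ell^{(2)}$ the weights \eqref{eq:weights} at the pair $(\alpha\tilde\alpha,\beta\tilde\beta)$. Then
\[
\tfrac12\big(h_*\tilde h+h\tilde h_*\big)\le h^{(2)}-\ell^{(2)} .
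\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

So far we have used little about $K$ beyond its decay. Its Gaussian form enters through the following identities. Fix $j$. For every coordinate index $\nu$ of $x$, define
\[
y^\nu(x_j):=\int x^\nu K\prod_{i\ne j}f_i,
\]
where the integral is over all blocks except $j$. We have $\nabla K=-(Px)K$, so integration by parts gives
\begin{equation}\label{eq:parts}
\begin{aligned}
T_{jk}(x^\nu f_k)&=y^\nu,& T_{jk}(\partial_\nu f_k)&=(Py)^\nu&&\text{for }\nu\in I_k,\ k\ne j,\\
x^\nu g_j&=y^\nu,&\partial_\nu g_j&=-(Py)^\nu&&\text{for }\nu\in I_j .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:center}
For every $j$ and every $\nu\in I_j$, the functions $x^\nu f_j$ and $\partial_\nu f_j$ belong to $H_j^0$.
\end{lemma}

\begin{proof}
They belong to $H_j$ by Lemma \ref{lem:calc}(b). For $D$ as in that lemma, put $\zeta:=\int(Df_j)g_j$. Integrating by parts shows that $\int f_j\bar Dg_j=-\zeta$. On the other hand, \eqref{eq:cov} and \eqref{eq:diag} show that this integral equals $\frac{p_j}2\bar\zeta-(1-\frac{p_j}2)\zeta$. Hence $\re\zeta=0$.

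It follows that the numbers $\mu^\nu:=\int x^\nu f_jg_j$ are real and the numbers $\varpi^\nu:=\int(\partial_\nu f_j)g_j$ are imaginary. Collect them over all blocks into vectors $\mu$ and $\varpi$. One more integration by parts gives $\varpi=P\mu$. Taking real parts yields $(\re P)\mu=0$, and therefore $\mu=\varpi=0$.
\end{proof}

\begin{lemma}[Rotation]\label{lem:rot}
Let $F_j:=\cR(f_j\otimes\tilde f_j)$. Then $(\Delta_j\otimes1)F_j=0$ for every $j$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:center}, $F_j$ is a finite sum of elementary tensors in $H_j^0\otimes\tilde H_j^0$. Fix $j$. Since $P$ is symmetric, the sum of
$y^\nu\otimes(P\tilde y)^\nu-(Py)^\nu\otimes\tilde y^\nu$
over all $\nu$ vanishes. Split this sum into the parts with $\nu\in I_j$ and $\nu\notin I_j$, and apply \eqref{eq:parts} to each. We obtain
\begin{equation}\label{eq:rot}
\sum_{k\ne j}(T_{jk}\otimes\tilde T_{jk})F_k=\cR(g_j\otimes\tilde g_j).
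\end{equation}
By Lemma \ref{lem:calc}(c), $F_j$ is supported where $(\alpha\tilde\alpha,\beta\tilde\beta)\ne(0,0)$, the integral $\int h^{(2)}|F_j|^2$ is finite, and
\[
\re\int F_j\,\cR(g_j\otimes\tilde g_j)=\int h^{(2)}|F_j|^2-\re\int\ell^{(2)}F_jF_j^\tau
\ge\int\big(h^{(2)}-\ell^{(2)}\big)|F_j|^2 .
\]
The last step uses $\ell^{(2)}\ge0$ and the symmetry of $\ell^{(2)}$ under transposition. Sum over $j$, and bound the left side using \eqref{eq:rot} and Lemmas \ref{lem:sub} and \ref{lem:scalar}. The integrals cancel, leaving
\[
\sum_j\big\langle F_j,(\Delta_j\otimes1+1\otimes\tilde\Delta_j)F_j\big\rangle\le0 .
\]
All the operators in this sum are positive semidefinite, so the claim follows.
\end{proof}

\begin{lemma}[Strictness]\label{lem:strict}
For $j\ge1$, the vectors $\Delta_j(x^\nu f_j)$, $\nu\in I_j$, are linearly independent.
\end{lemma}

\begin{proof}
We first show that real linear perturbations in block $j$ lie in the range of $\Theta-1$. Let $w=(w_0,\dots,w_m)$ be a real vector with $w_k=0$ for $k\ne j$, and put $\theta:=(\re P)^{-1}w$. For each block $k$ define
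\[
D_k:=\theta_k\cdot\nabla-\ii\,((\im P)\theta)_k\cdot x_k,\qquad
\chi_k:=\big(\theta_k\cdot\nabla-(P\theta)_k\cdot x_k\big)f_k=D_kf_k-(w_k\cdot x_k)f_k .
\]
Then $\chi\in H^0$ by Lemma \ref{lem:center}. Apply \eqref{eq:parts} in block $k$ and use $\theta\cdot Py=P\theta\cdot y$. This gives
\[
\sum_{i\ne k}T_{ki}\chi_i=\big(\theta_k\cdot\nabla+(P\theta)_k\cdot x_k\big)g_k=\bar D_kg_k+(w_k\cdot x_k)g_k .
\]
Now substitute into \eqref{eq:theta}, and use \eqref{eq:cov} together with $g_j-\ell f_j=hf_j$. We find that $(\Theta\chi)_k=D_kf_k+(w_k\cdot x_k)f_k$ for every $k$. Hence
\begin{equation}\label{eq:range}
\Theta\chi-\chi=2(w_j\cdot x_j)f_j,
\end{equation}
where the right side is viewed as an element of $H^0$ supported in block $j$.

Suppose that $\phi=(c\cdot x_j)f_j$ satisfies $\Delta_j\phi=0$ for some $c\in\C^{n_j}$. Since $1-\Theta^2\succeq0$, we have $\Theta^2\phi=\phi$. Thus $\psi:=\phi+\Theta\phi$ is fixed by $\Theta$. By symmetry of $b$,
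\[
\re\langle\Theta\chi-\chi,\psi\rangle=\re\langle\Theta\psi-\psi,\chi\rangle=0 .
\]
In coordinates, $\psi_j=\phi+(\ell/h)\bar\phi$. Choosing $w_j=\re c$ in \eqref{eq:range} therefore gives
\[
\int(h+\ell)\,(\re c\cdot x_j)^2|f_j|^2=0,
\]
so $\re c=0$. The same argument applied to $\ii\phi$ gives $\im c=0$.
\end{proof}

\begin{lemma}\label{lem:unique}
There are Gaussians $f_1,\dots,f_m$ at which $\Gamma_\eps$ attains its norm $M_\eps$. Every tuple of nonzero functions attaining the norm consists of scalar multiples of these.
\end{lemma}

\begin{proof}
A tuple attaining the norm of $\Gamma_\eps$ extends, after normalization, to a maximizer of $\Lambda$. Maximizers exist by Lemma \ref{lem:smooth}. Let $f$ and $\tilde f$ be any two of them, and let $j\ge1$. Lemma \ref{lem:rot} says that
\[
\sum_{\nu\in I_j}\Delta_j(x^\nu f_j)\otimes\partial_\nu\tilde f_j=\sum_{\nu\in I_j}\Delta_j(\partial_\nu f_j)\otimes x^\nu\tilde f_j .
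\]
By Lemma \ref{lem:strict}, each $\partial_\nu\tilde f_j$ is then a linear combination of the functions $x^\mu\tilde f_j$, $\mu\in I_j$. Thus $\nabla\tilde f_j=-(\tilde Ax_j)\tilde f_j$ for some matrix $\tilde A$. Since $\tilde f_j$ is $C^1$, we may integrate along rays to get
\[
\tilde f_j=\tilde f_j(0)\,e^{-x_j^T\tilde Ax_j/2}.
\]
Differentiating this formula shows that $\tilde A$ is symmetric, and integrability gives $\re\tilde A\succ0$.

Interchanging the two maximizers shows that $f_j$ is also Gaussian, say with matrix $A$. Consequently
\[
F_j=\sum_{\nu,\mu\in I_j}(A-\tilde A)_{\nu\mu}\;x^\nu f_j\otimes x^\mu\tilde f_j .
\]
A second application of Lemmas \ref{lem:rot} and \ref{lem:strict} gives $A=\tilde A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f^\eps$ be the Gaussian tuple of Lemma \ref{lem:unique}. Both $e^{-\eps N}$ and $R_\eps$ are contractions, and $R_\eps f_j^\eps$ is Gaussian. Therefore
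\begin{equation}\label{eq:Meps}
M_\eps\le\frac{\|\Gamma(R_\eps f^\eps)\|_{S^q}}{\prod_j\|R_\eps f_j^\eps\|_{p_j}}\le M_g .
\end{equation}
Now let the $f_j$ be arbitrary Schwartz functions. As $\eps\to0$, we have $R_\eps f_j\to f_j$ in the Schwartz topology and $e^{-\eps N}\to1$ strongly. So $\Gamma_\eps(f)\to\Gamma(f)$ in the weak operator topology, in which Schatten norms are lower semicontinuous. It follows that $M\le\liminf_{\eps\to0}M_\eps$. Together with \eqref{eq:Meps} and $M_g\le M$, this proves
\begin{equation}\label{eq:limit}
M=M_g=\lim_{\eps\to0}M_\eps .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
For the direct sum datum, reflect the second group of variables in every input. By (W2) with $U=\operatorname{diag}(I,-I)$, this conjugates $\Gamma_\eps(f)$ by a unitary. By Lemma \ref{lem:unique}, the maximizing Gaussians are invariant under the reflection. Their quadratic forms thus have no cross terms, and each Gaussian is a product. Hence $M_\eps$ is multiplicative, and \eqref{eq:limit} completes the proof.
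\end{proof}

\section{Proof of Theorem \ref{thm:HY}}\label{sec:HY}

Put $q:=p'$. We first treat the Weyl transform, which is the map $\Gamma$ of the datum with $m=1$, $Q=0$, and $B_1$ and $L$ equal to the identity of $\C^d$.

\begin{proof}[Proof of \eqref{eq:weylHY}]
The smoothing $R_\eps$ commutes with the maps $f\mapsto f\circ U$ for $U\in U(d)$, and with the map $f\mapsto\overline{f(-\,\cdot)}$. By (W2), the first maps conjugate $\Gamma_\eps(f)$ by a unitary. By (W1), the last replaces it by its adjoint. All of them preserve $\|f\|_p$.

Lemma \ref{lem:unique} therefore shows that the quadratic form of the maximizer $f^\eps$ is real and invariant under $U(d)$. So $f^\eps$ is a multiple of $e^{-a|z|^2}$ for some $a>0$, and $R_\eps f^\eps$ has the same form. By \eqref{eq:Meps} and \eqref{eq:limit}, it is enough to consider these functions.

Using (W4) and summing a geometric series, we find
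\[
\frac{\|W(e^{-a|z|^2})\|_{S^q}}{\|e^{-a|z|^2}\|_p}=\varrho(a)^d,\qquad
\varrho(a):=\frac{(pa)^{1/p}}{\big[(a+\frac12)^q-|a-\frac12|^q\big]^{1/q}} .
\]
Let $a_+:=\max(a,\frac12)$ and $a_-:=\min(a,\frac12)$. The function $u\mapsto u^{q-1}$ is convex, so
\[
(a+\tfrac12)^q-|a-\tfrac12|^q=q\int_{a_+-a_-}^{a_++a_-}u^{q-1}\,du\ge2qa_-a_+^{q-1}=qa\,a_+^{q-2}\ge qa^{q-1}.
\]
Since $(q-1)/q=1/p$, this gives $\varrho(a)\le p^{1/p}q^{-1/q}=\kappa_p^2$. Moreover $\varrho(a)\to\kappa_p^2$ as $a\to\infty$. This proves \eqref{eq:weylHY} and its sharpness.
\end{proof}

\begin{proof}[Proof of \eqref{eq:heisHY}]
Let $F^\lambda(z):=\int F(z,t)e^{2\pi\ii\lambda t}\,dt$. For $\lambda>0$ we have
\[
\pi_\lambda(F)=\lambda^{-d}\,W\big(F^\lambda(\cdot/\sqrt\lambda)\big),
\]
and for $\lambda<0$ the same formula holds with $|\lambda|$ in the scalings and with $z$ conjugated. Hence \eqref{eq:weylHY} gives
\begin{equation}\label{eq:fiber}
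|\lambda|^{d/q}\,\|\pi_\lambda(F)\|_{S^q}\le\kappa_p^{2d}\,\|F^\lambda\|_p .
\end{equation}
Since $q\ge p$, Minkowski's inequality followed by \eqref{eq:beckner} on $\R$ yields
\[
\Big(\int\|F^\lambda\|_p^q\,d\lambda\Big)^{1/q}
\le\Big(\int\Big(\int|F^\lambda(z)|^q\,d\lambda\Big)^{p/q}dz\Big)^{1/p}\le\kappa_p\|F\|_p .
\]
Combining this with \eqref{eq:fiber} proves \eqref{eq:heisHY}.

For sharpness, take $F=e^{-a|z|^2-\pi t^2}$. Both inequalities in the last display are then equalities, and \eqref{eq:fiber} holds with equality once $\kappa_p^{2d}$ is replaced by $\varrho(a/|\lambda|)^d$. Now let $a\to\infty$ and apply dominated convergence.
\end{proof}

\section{Conditions on the exponents}\label{sec:range}

The hypothesis $p_j\le2$ gave us $\ell\ge0$, which was used in Lemma \ref{lem:rot}. Some such hypothesis is necessary.

\begin{claim}
For $p_1=2$ and any $2<p_2<\infty$, there is a datum with $m=2$ and $d=0$ for which $M>M_g$.
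\end{claim}

\begin{proof}
Let $r:=p_2'<2$ and $\rho:=(2/r)^{1/4}>1$. The Bargmann transform
\[
\mathcal Bf(z):=\pi^{-1/4}\int_\R e^{-z^2/2+\sqrt2\,zx-x^2/2}f(x)\,dx
\]
is a unitary map from $L^2(\R)$ onto the entire functions in $L^2(\gamma)$, where $\gamma:=e^{-|z|^2}dz$ \cite{Fol}. Consider the form
\[
\int_\C\mathcal Bf_1(\rho z)\,f_2(z)\,e^{-|z|^2/r}\,dz .
\]
The modulus of its kernel is at most $e^{(\rho^2/2-1/r)|z|^2}\le1$, so up to a constant factor it comes from an oscillatory datum. Its supremum over $\|f_2\|_{p_2}=1$ is $\|\mathcal Bf_1(\rho\,\cdot)\|_{L^r(\gamma)}$.

If $f_1$ is Gaussian, then after scaling $\mathcal Bf_1=e^{cz^2/2}$ with $|c|<1$. Since $r^2\rho^4/4=r/2<1$, Bernoulli's inequality gives
\[
\|\mathcal Bf_1(\rho\,\cdot)\|_{L^r(\gamma)}=\big(1-\tfrac r2|c|^2\big)^{-1/(2r)}\le(1-|c|^2)^{-1/4}=\|f_1\|_2 .
\]
So the form has norm at most one on Gaussians.

Now take $\mathcal Bf_1=1+tz^3$, and note that $\int|z|^6d\gamma=6$. The function $|1+w|^r-1-r\re w$ is bounded by a constant times $|w|^2$, so dominated convergence gives
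\[
\|f_1\|_2=1+3t^2+o(t^2),\qquad
\|\mathcal Bf_1(\rho\,\cdot)\|_{L^r(\gamma)}=1+\tfrac r4\cdot6\rho^6t^2+o(t^2)=1+3\rho^2t^2+o(t^2).
\]
For small $t\ne0$ the ratio of the second quantity to the first exceeds one.
\end{proof}

\section{A special case}\label{sec:special}

We illustrate the multilinear statement with twisted convolution on $\C^d$,
\[
(f_1\natural f_2)(u):=\int f_1(z)f_2(u-z)\,e^{\ii\im(z\cdot\bar u)}\,dz .
\]
This is the product for which $W(f_1\natural f_2)=W(f_1)W(f_2)$. Taking absolute values gives Young's inequality, which holds only when $\sum_j1/p_j=2$ in the notation below. For smaller values of this sum, boundedness is due to the oscillation.

\begin{claim}
Let $1<p_1,p_2,p_3\le2$, and suppose that $\lambda_0:=1-\frac12\sum_j1/p_j\ge0$. Put $\lambda_j:=1-\lambda_0-1/p_j$ for $j=1,2,3$. Then
\[
\|f_1\natural f_2\|_{p_3'}\le C^d\,\|f_1\|_{p_1}\|f_2\|_{p_2},\qquad
C:=4^{\lambda_0}\prod_{j=1}^3p_j^{1/p_j}\prod_{k=0}^3\lambda_k^{\lambda_k},
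\]
where $0^0=1$. The constant is best possible.
\end{claim}

\begin{proof}
By duality, the best constant is the norm $M$ of the scalar form
\[
\iint f_1(z)f_2(w)f_3(z+w)\,e^{\ii\im(z\cdot\bar w)}\,dz\,dw .
\]
This form is invariant under the simultaneous action of $U(d)$. It is conjugated when every $f_j(z)$ is replaced by $\overline{f_j(\bar z)}$. Both operations commute with $R_\eps$. As in Section \ref{sec:HY}, it is therefore enough to take $f_j=e^{-a_j|z|^2}$ with $a_j>0$. Evaluating the Gaussian integral gives
\[
M^{1/d}=\sup_{a_j>0}\frac{\prod_j(p_ja_j)^{1/p_j}}{\frac14+a_2a_3+a_3a_1+a_1a_2}.
\]
The numbers $\lambda_0,\dots,\lambda_3$ are nonnegative and sum to one. They satisfy $\lambda_2+\lambda_3=1/p_1$, and similarly for the other two indices. The weighted inequality of arithmetic and geometric means thus bounds the denominator below by
\[
4^{-\lambda_0}\prod_{k=0}^3\lambda_k^{-\lambda_k}\prod_{j=1}^3a_j^{1/p_j}.
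\]
Equality holds when the four terms of the denominator are proportional to $\lambda_0,\dots,\lambda_3$. Since $\lambda_1,\lambda_2,\lambda_3>0$, this can be arranged when $\lambda_0>0$. When $\lambda_0=0$ it is approached as the $a_j$ tend to infinity in fixed proportion.
\end{proof}

At $\lambda_0=0$ the constant is the sharp Young constant of \cite{Bec,BL}. At $p_1=p_2=p_3=2$ it equals one, as it must, since $W$ is unitary onto $S^2$.

\section{Conclusion}\label{sec:end}

We have shown that Gaussians determine the norms of oscillatory Brascamp--Lieb integrals when all input exponents lie in $(1,2]$, and we have used this to find the Hausdorff--Young constant of the Heisenberg group. The argument never assumes that norms multiply under tensor products. That property, which is the starting point of the usual proofs, is obtained here as a corollary.

Theorem \ref{thm:main} does not contain all of Theorem \ref{thm:lieb}, since both parts of the latter allow some exponents above $2$. We do not know whether the pairwise condition $1/p_j+1/p_k\ge1$, which is Lieb's condition for two functions, suffices for three or more. We have also not characterized the data for which $M$ is finite, nor those for which it is attained. Finally, the representations of nilpotent groups of step three and higher involve polynomial phases of higher degree. The identity \eqref{eq:rot} fails for such phases, so the method does not apply to these groups as it stands.

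\begin{thebibliography}{99}
\bibitem{AJN} V. Anantharam, V. Jog and C. Nair, Unifying the Brascamp--Lieb inequality and the entropy power inequality, arXiv preprint, 2019.
\bibitem{BSL} A. Baklouti, K. Smaoui and J. Ludwig, Estimate of the $L^p$-Fourier transform norm on nilpotent Lie groups, \emph{J. Funct. Anal.} 199 (2003).
\bibitem{Bec} W. Beckner, Inequalities in Fourier analysis, \emph{Ann. of Math.} 102 (1975).
\bibitem{BM} S. Beigi and H. Mehrabi, From qubit tensorization to Gaussian optimizers in bosonic systems, arXiv:2610.28902, 2026.
\bibitem{Bha} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, Best constants in Young's inequality, its converse, and its generalization to more than three functions, \emph{Adv. Math.} 20 (1976).
\bibitem{CG} K. E. Cahill and R. J. Glauber, Ordered expansions in boson amplitude operators, \emph{Phys. Rev.} 177 (1969).
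\bibitem{Car} E. A. Carlen, Superadditivity of Fisher's information and logarithmic Sobolev inequalities, \emph{J. Funct. Anal.} 101 (1991).
\bibitem{CMMP} M. G. Cowling, A. Martini, D. M\"uller and J. Parcet, The Hausdorff--Young inequality on Lie groups, \emph{Math. Ann.} 375 (2019).
\bibitem{Fol} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.
\bibitem{GA1} Y. Gao and G. Adesso, Entanglement cost and classical capacity of multimode Gaussian states and channels, arXiv:2611.22915, 2026.
\bibitem{GA2} Y. Gao and G. Adesso, Gaussian is all you need: R\'enyi optimizers and optical channel simulation, arXiv:2611.33955, 2026.
\bibitem{GN} Y. Geng and C. Nair, The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages, \emph{IEEE Trans. Inform. Theory} 60 (2014).
\bibitem{GF} G. Gour and S. Friedland, The minimum entropy output of a quantum channel is locally additive, arXiv:1105.6122, 2011.
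\bibitem{IK} P. Ivanisvili and P. Kalantzopoulos, Multiversion of the Hausdorff--Young inequality, preprint.
\bibitem{KR} A. Klein and B. Russo, Sharp inequalities for Weyl operators and Heisenberg groups, \emph{Math. Ann.} 235 (1978).
\bibitem{Lie} E. H. Lieb, Gaussian kernels have only Gaussian maximizers, \emph{Invent. Math.} 102 (1990).
\bibitem{WH} R. F. Werner and A. S. Holevo, Counterexample to an additivity conjecture for output purity of quantum channels, \emph{J. Math. Phys.} 43 (2002).
\end{thebibliography}

\appendix
\section{Supporting results for Theorem \ref{thm:main}}\label{app}

In both proofs we write $r:=p-1\in(0,1]$.

\begin{proof}[Proof of Lemma \ref{lem:calc}]
\emph{(a), $j\ge1$.} The functions $\phi$ with $\phi/f$ bounded are dense in $H_j$. Those that also lie in the hyperplane $H_j^0$ are therefore dense in it. For such $\phi$, Taylor's formula gives, in coordinates,
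\[
\|f+t\phi\|_p^p=1+\frac{pt^2}2\int|f|^{p-2}\big[r(\re\phi)^2+(\im\phi)^2\big]+O(t^3).
\]
The linear term vanishes because $\int\phi g=0$. Since $h-\ell=r|f|^{p-2}$ and $h+\ell=|f|^{p-2}$, this is the claim.

\emph{(a), $j=0$.} Take $\phi\in H_0^0$ with finitely many nonzero coordinates. Such $\phi$ are dense for the same reason. Then $f+t\phi$ is the direct sum of a finite matrix $X+tY$ and an operator that does not depend on $t$. Write
\[
\|X+tY\|_{S^p}^p=\tfrac12\tr|\hat X+t\hat Y|^p,\qquad
\hat X:=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\quad
\hat Y:=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}.
\]
The nonzero eigenvalues of $\hat X$ are the numbers $\pm\sigma_a$. Because $\phi$ is supported in $\Omega_0$, the compression of $\hat Y$ to $\ker\hat X$ vanishes. The eigenvalues of $\hat X+t\hat Y$ that tend to zero are thus $O(t^2)$, and they contribute $O(t^{2p})=o(t^2)$.

We may therefore replace $|\cdot|^p$ by a smooth function $\varphi$ that vanishes near $0$ and agrees with $|\cdot|^p$ near each $\pm\sigma_a\ne0$. By the Daleckii--Krein formula \cite[Chapter V]{Bha}, the second derivative of $\tr\varphi(\hat X+t\hat Y)$ at $t=0$ is
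\[
\sum_{\mu,\nu}\frac{\varphi'(\lambda_\mu)-\varphi'(\lambda_\nu)}{\lambda_\mu-\lambda_\nu}\,|\hat Y_{\mu\nu}|^2,
\]
computed in an eigenbasis of $\hat X$ with eigenvalues $\lambda_\mu$.

For $\sigma_a\sigma_b>0$, eigenvalues of equal sign give entries of modulus $|\phi_{ab}+\bar\phi_{ba}|/2$, with divided difference $p(h-\ell)$. Eigenvalues of opposite sign give entries of modulus $|\phi_{ab}-\bar\phi_{ba}|/2$, with divided difference $p(h+\ell)$. If exactly one of $\sigma_a,\sigma_b$ vanishes, then $\ell=0$, the divided difference is $ph$, and $\phi_{ab}$ contributes four entries of modulus $|\phi_{ab}|/\sqrt2$. The first derivative vanishes because $\sum_a\sigma_a^r\phi_{aa}=0$. Summing the contributions gives
\[
\|f+t\phi\|^p=1+\frac{pt^2}2\Big(\int h|\phi|^2-\re\int\ell\phi\phi^\tau\Big)+o(t^2),
\]
as required.

\emph{(b) and (c), $j\ge1$.} The gradient of the $C^1$ function $f$ vanishes almost everywhere on $\{f=0\}$. On $\Omega_j$, the relation $f=|g|^{p'-2}\bar g$ gives
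\[
|f|^{p-2}|\nabla f|^2\le C|g|^{p'-2}|\nabla g|^2,\qquad |f|^p=|g|^{p'} .
\]
Both right sides are integrable against any polynomial, since $g$ is Schwartz and $p'\ge2$. Hence $Df\in H_j$. For a real vector field $D$, differentiating $g=|f|^{p-2}\bar f$ gives \eqref{eq:cov}. For $D=\ii\,w\cdot x$, equation \eqref{eq:cov} reduces to $g=(h+\ell)f$. The operator $\cR$ is a real vector field with linear coefficients, and $f\otimes\tilde f$ is related to $g\otimes\tilde g$ as $f$ is to $g$. So the same argument proves (c).

\emph{(b) and (c), $j=0$.} In both cases $D=D_s+D_t$. Here $D_s$ acts on the variables of the $u_a$ and $D_t$ on those of the $v_b$, and each is skew-symmetric on Schwartz functions. In case (c) the singular functions are $u_a\otimes\tilde u_{a'}$ and $v_b\otimes\tilde v_{b'}$, and the singular values are $\sigma_a\tilde\sigma_{a'}$. The following argument therefore covers both cases.

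Since $g$ is Schwartz,
\begin{equation}\label{eq:sum}
\sum_b\sigma_b^{2r}\|D_su_b\|_2^2+\sum_a\sigma_a^{2r}\|D_tv_a\|_2^2=\|\bar D_sg\|_2^2+\|\bar D_tg\|_2^2<\infty .
\end{equation}
As $\sigma_a\le1$ and $r\le1$, the expansion of $f$ may be differentiated term by term in $L^2$. Put $\mu:=\langle u_a,D_su_b\rangle$ and $\nu:=\langle v_b,D_tv_a\rangle$. Omitting terms whose singular value is zero, we get
\[
(Df)_{ab}=\sigma_b\mu+\sigma_a\nu,\qquad (\bar Dg)_{ab}=\sigma_b^r\bar\mu+\sigma_a^r\bar\nu .
\]
In particular $Df$ vanishes where $\sigma_a=\sigma_b=0$. By \eqref{eq:wbounds},
\[
h\,|(Df)_{ab}|^2\le2\sigma_b^p|\mu|^2+2\sigma_a^p|\nu|^2 .
\]
This is summable by \eqref{eq:sum}, because $p\ge2r$.

When $\sigma_a\sigma_b>0$, skew-symmetry gives $(Df)_{ba}=-\sigma_a\bar\mu-\sigma_b\bar\nu$. Otherwise $\ell=0$. In either case, \eqref{eq:cov} follows from the identities
\[
h\beta+\ell\alpha=\beta^r,\qquad h\alpha+\ell\beta=\alpha^r,
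\]
which are immediate from \eqref{eq:weights}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scalar}]
Both sides are homogeneous of degree $p-2$ in each of the two pairs, and continuous on the stated domain. We may thus assume that $(\alpha,\beta)=(e^\omega,e^{-\omega})$ and $(\tilde\alpha,\tilde\beta)=(e^{\tilde\omega},e^{-\tilde\omega})$, with $\omega$, $\tilde\omega$ and $\omega+\tilde\omega$ nonzero. Put
\[
\eta:=h+\ell=\frac{\cosh r\omega}{\cosh\omega},\qquad
\rho:=\frac{h-\ell}{h+\ell}=\frac{\tanh r\omega}{\tanh\omega},
\]
and define $\tilde\eta,\tilde\rho$ in the same way. Then $h=\eta(1+\rho)/2$ and $h_*=2\eta\rho/(1+\rho)$. Hence
\[
h_*\tilde h+h\tilde h_*=\eta\tilde\eta\Big[\rho+\tilde\rho-\frac{(\rho-\tilde\rho)^2}{(1+\rho)(1+\tilde\rho)}\Big]\le\eta\tilde\eta\,(\rho+\tilde\rho).
\]
The addition formula for $\sinh$ gives
\[
2\big(h^{(2)}-\ell^{(2)}\big)=\frac{2\sinh r(\omega+\tilde\omega)}{\sinh(\omega+\tilde\omega)}
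=\eta\tilde\eta\Big[\rho+\tilde\rho+(\rho-\tilde\rho)\,\frac{\tanh\omega-\tanh\tilde\omega}{\tanh\omega+\tanh\tilde\omega}\Big].
\]
The last fraction has the sign of $|\omega|-|\tilde\omega|$. The function $\rho$ is even in $\omega$. It is nondecreasing for $\omega>0$, because its logarithmic derivative is
\[
\frac{2r}{\sinh2r\omega}-\frac2{\sinh2\omega}\ge0 .
\]
So the last term in the bracket is nonnegative, and the lemma follows.
\end{proof}

\end{document}
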